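\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The Erd\H os-Hajnal bound is nearly optimal for three or more colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 1989, Erd\H os and Hajnal proved that if a $q$-coloring of the edges of $K_n$ avoids a fixed colored clique, then some color is missing on a set of $e^{c\sqrt{\log n}}$ vertices. We show that the exponent $1/2$ in their theorem is best possible for every $q\geq 3$. We construct colorings that avoid a fixed colored $K_4$ and in which every set of $e^{O(\sqrt{\log n\log\log n})}$ vertices spans all $q$ colors. Hence, for almost every forbidden pattern, the extremal function in the multicolor Erd\H os-Hajnal problem is $e^{(\log n)^{1/2+o(1)}}$, far below the conjectured power of $n$.

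We also disprove a conjecture of Conlon, Fox, and Sudakov, according to which every graph with a forbidden induced subgraph has two vertex sets, of sizes $n^{\Omega(1)}$ and $\Omega(n)$, with all or none of the edges between them. This holds for graphs of bounded VC-dimension, but we show that it fails for $K_4$-free graphs, even if the smaller set is only required to have polylogarithmic size. Consequently, it fails for every forbidden graph on at least $18$ vertices.
\end{abstract}

\section{Introduction}

A typical graph on $n$ vertices has no clique or independent set of more than $O(\log n)$ vertices. Erd\H os and Hajnal \cite{EH} discovered that forbidding a single induced subgraph changes the picture. If $G$ is \emph{$H$-free}, that is, if it has no induced copy of a fixed graph $H$, then $G$ has a clique or an independent set of size $e^{c\sqrt{\log n}}$, where $c=c(H)>0$. They conjectured that the right bound is a power of $n$.

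Much stronger bounds are known under additional assumptions. Fox, Pach, and Suk \cite{FPS} obtained $e^{(\log n)^{1-o(1)}}$ for graphs of bounded VC-dimension, a class that contains many of the graphs arising in geometry. Nguyen, Scott, and Seymour \cite{NSS} then proved a polynomial bound for this class, and Sun, Wang, and Zeng \cite{SWZ} improved its exponent. The conjecture has recently been verified when $H$ is a path, by Nguyen \cite{N} and by Huang, Zhou, and Zhou \cite{HZZ}. For general $H$, on the other hand, the original estimate has been improved only to $e^{c\sqrt{\log n\log\log n}}$, by Buci\'c, Nguyen, Scott, and Seymour \cite{BNSS}. It is natural to ask whether the square root is an artifact of the proof, or whether it reflects what actually happens when the VC-dimension is unbounded.

Erd\H os and Hajnal stated both their theorem and their conjecture for an arbitrary number of colors. We answer the above question whenever there are at least three. A \emph{$q$-coloring} is a coloring of the edges of a complete graph with colors from $[q]=\{1,\ldots,q\}$. Fix a $q$-coloring $H$, called the \emph{pattern}; it need not use all the colors. A $q$-coloring is \emph{$H$-free} if none of its vertex subsets induces a copy of $H$ with the same colors. Let $h_q(n,H)$ be the largest $h$ such that every $H$-free $q$-coloring of $K_n$ has $h$ vertices that span at most $q-1$ colors. The theorem of Erd\H os and Hajnal \cite{EH} (see also \cite{FGP}) states that for every $q\geq2$ and every pattern $H$ there is $c>0$ with
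\begin{equation}\label{EHbound}
h_q(n,H)\geq e^{c\sqrt{\log n}}.
\end{equation}
Their multicolor conjecture asserts that $h_q(n,H)\geq n^{c}$. Fox, Grinshpun, and Pach \cite{FGP} determined the order of magnitude when $q=3$ and $H$ is a rainbow triangle, and in that case it is indeed polynomial. Axenovich, Riasanovsky, and Weber \cite{ARW} studied the effect of colors that do not appear in $H$, and Conlon, Fox, and R\"odl \cite{CFR} connected the case of a rainbow triangle and four colors to hypergraph Ramsey numbers. As far as we know, all published upper bounds on $h_q(n,H)$ are at least a fixed power of $n$.

A \emph{monochromatic cut} of a vertex set is a partition into two nonempty parts such that all edges between the parts have the same color. Our main result is the following.

\begin{theorem}\label{main}
For every $q\geq 3$ and every sufficiently large $n$, there is a $q$-coloring of $K_n$ with the following two properties.
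\begin{enumerate}
\item[(i)] Every set of at least two vertices that spans no edge of color $q$ has a monochromatic cut.
\item[(ii)] Every set of at least $e^{200\sqrt{\log n\log\log n}}$ vertices spans all $q$ colors.
\end{enumerate}
\end{theorem}

After permuting the colors, Theorem \ref{main} and (\ref{EHbound}) give the following.

\begin{corollary}\label{order}
Let $q\geq3$. Suppose that the pattern $H$ contains a set of at least two vertices that misses some color and has no monochromatic cut. Then there is $c>0$ such that, for all large $n$,
$$e^{c\sqrt{\log n}}\leq h_q(n,H)\leq e^{200\sqrt{\log n\log\log n}}.$$
In particular, $h_q(n,H)=e^{(\log n)^{1/2+o(1)}}$.
\end{corollary}

For example, partition the edges of $K_4$ into a red path and a blue path, each with three edges. Both color classes are connected, so there is no monochromatic cut. Thus, for every $q\geq 3$, the corollary applies to every pattern that contains this one, and hence to almost all patterns. For $q\geq4$, it also applies to the rainbow triangle. For all of these patterns, the estimate (\ref{EHbound}) is correct up to a factor $O(\sqrt{\log\log n})$ in the exponent. Our construction needs a third color, and it does not settle the case $q=2$.

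\bigskip

\noindent \textbf{Pure pairs with one linear side.} A pair $(A,B)$ of disjoint vertex sets in a graph is \emph{pure} if all or none of the edges between $A$ and $B$ are present. Erd\H os, Hajnal, and Pach \cite{EHP} proved the bipartite analogue of the Erd\H os-Hajnal conjecture: every $H$-free graph has a pure pair with both sides of size $n^{\Omega(1)}$. One cannot make both sides linear, even in graphs of bounded VC-dimension \cite{FPS}. Conlon, Fox, and Sudakov \cite{CFS} conjectured that one side can be made linear. That is, for every graph $H$ there should be $\varepsilon>0$ such that every $H$-free graph on $n>1$ vertices has a pure pair with
$$|A|\geq\varepsilon n^{\varepsilon}\qquad\mbox{and}\qquad |B|\geq\varepsilon n.$$
Chudnovsky, Fox, Scott, Seymour, and Spirkl \cite{CFSSS} studied the version for graphs of maximum degree less than $\varepsilon n$. They proved it whenever $H$ is triangle-free and its vertices can be split into an independent set and a set inducing a graph of maximum degree at most one. Our second result refutes both versions.

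\begin{theorem}\label{dominate}
Let $n$ be sufficiently large and let $n^{-1/8}\leq\delta\leq1/2$. There is a $K_4$-free graph on $n$ vertices with maximum degree at most $\delta n$ such that, for every set $A$ of at least $1200\,\delta^{-3}\log n$ vertices, all but at most $\delta n$ vertices have a neighbor in $A$.
\end{theorem}

Neither this graph nor its complement has a pure pair with $|A|\geq1200\,\delta^{-3}\log n$ and $|B|>\delta n$. Taking $\delta=1/\log n$ and recalling that the Ramsey number $R(4,4)$ equals $18$, we obtain the following.

\begin{corollary}\label{pure}
Let $H$ be a graph with a clique or an independent set of size four; in particular, $H$ can be any graph on at least $18$ vertices. For all large $n$, there is an $H$-free graph on $n$ vertices that has no pure pair with $|A|\geq1200\log^4n$ and $|B|>n/\log n$.
\end{corollary}

For graphs of bounded VC-dimension, the conjecture of Conlon, Fox, and Sudakov is true, and we include the short argument in Section \ref{remarks}. So here the assumption of bounded VC-dimension cannot be weakened to that of a forbidden induced subgraph.

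\bigskip

\noindent \textbf{Organization.} The coloring for Theorem \ref{main} is a random sample from a much larger coloring, which we define in Section \ref{construction}. Its points sit at the leaves of a binary tree and carry one label for each level. The color of a pair is read from a sparse bipartite graph, using the labels at the level where the two points separate. Section \ref{density} contains the main step. There we show that a set in which some color is rare must have severely restricted labels at each level where it branches, so that a large set of this kind cannot exist. We complete the proof of Theorem \ref{main} in Section \ref{sampling}, prove Theorem \ref{dominate} in Section \ref{kfour}, and end with some remarks and open problems.

All logarithms are natural. We use the Chernoff bounds $\Pr[Z\geq2\mu]\leq e^{-\mu/3}$ and $\Pr[Z\leq\mu/2]\leq e^{-\mu/8}$ for a binomial random variable $Z$ with mean $\mu$.

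\section{A coloring with monochromatic cuts}\label{construction}

Fix $q\geq3$. We begin with a colored version of Erd\H os's construction \cite{E59} of graphs with large girth.

\begin{lemma}\label{gadget}
Let $X_0,X_1$ be disjoint sets of size $m$, where $m$ is sufficiently large in terms of $q$. There is a coloring $\gamma$ of the pairs between $X_0$ and $X_1$ with colors from $[q]$ such that, if $\Gamma$ denotes the bipartite graph formed by the pairs of color different from $q$, then
\begin{enumerate}
\item[(a)] $\Gamma$ has no cycle of length at most $8$;
\item[(b)] $\Gamma$ has maximum degree at most $m^{1/2}$;
\item[(c)] all $q$ colors appear between any $Y_0\subset X_0$ and $Y_1\subset X_1$ with $|Y_0|,|Y_1|\geq m^{19/20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Color the pairs independently, giving each of the colors $1,\ldots,q-1$ probability $p=m^{-9/10}$ and giving color $q$ the remaining probability. The expected number of cycles of length at most $8$ in $\Gamma$ is at most $\sum_{k=2}^4(qpm)^{2k}=O(m^{4/5})$. So with probability $1-o(1)$ there are at most $m^{9/10}$ such cycles. By the Chernoff bound, with probability $1-o(1)$ all degrees in $\Gamma$ are at most $2qm^{1/10}\leq m^{1/2}$.

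Let $y=\lceil m^{19/20}\rceil$. For fixed $y$-element sets $Y_0,Y_1$ and a fixed color $c<q$, the number of pairs of color $c$ between $Y_0$ and $Y_1$ has mean $py^2\geq m$. Hence it is at most $m/2$ with probability at most $e^{-m/8}$. There are at most $qm^{2y}=e^{o(m)}$ choices of $(Y_0,Y_1,c)$, so with probability $1-o(1)$ this happens for none of them.

Fix an outcome with these three properties, and recolor one edge of each short cycle with color $q$. Then (a) and (b) hold. Since at most $m^{9/10}<m/2$ pairs were recolored, (c) holds for the colors less than $q$. For color $q$, it follows from (b).
\end{proof}

Let $X=X_0\cup X_1$. We call $X_0$ and $X_1$ the two \emph{sides}. A \emph{star} is a set of the form $\{x:\gamma(x,z)=c\}$, where $z\in X$ and $c<q$. By (b), every star has at most $m^{1/2}$ elements. We say that $x,x'\in X$ \emph{clash} if they are joined in $\Gamma$ to a common neighbor by edges of different colors. No element clashes with itself. The next lemma shows that clashes are rare unless a single star has substantial weight, and that they can be eliminated by passing to that star.

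\begin{lemma}\label{clash}
Two elements of the same star do not clash. If $\nu$ is a probability distribution on $X$ that gives every star weight at most $\eta$, then two independent samples from $\nu$ clash with probability at most $\sqrt{q\eta}$.
\end{lemma}

\begin{proof}
Two distinct elements of the star $\{x:\gamma(x,z)=c\}$ have no common neighbor other than $z$, as $\Gamma$ has no $4$-cycle. This proves the first statement.

Let $x\neq x'$. We claim that all elements that clash with both $x$ and $x'$ lie in the neighborhood of a single vertex of $\Gamma$. Each such element $y$ is different from $x$ and $x'$, and gives a walk $x,a,y,b,x'$ in $\Gamma$. If $a=b$, then $x,a,x'$ is a path of length $2$, and if $a\neq b$, then the walk is a path of length $4$. By Lemma \ref{gadget}(a), there is at most one path of length at most $4$ from $x$ to $x'$. If this path is $x,z,x'$, then every such $y$ is a neighbor of $z$. If it has length $4$, then $y$ is its midpoint, and so is unique. The claim follows.

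Now let $x,x',y$ be independent samples from $\nu$, and let $\theta$ be the probability that two samples clash. By the Cauchy-Schwarz inequality, $y$ clashes with both $x$ and $x'$ with probability at least $\theta^2$. A neighborhood is a union of $q-1$ stars, so by the claim the case $x\neq x'$ contributes at most $(q-1)\eta$ to this probability. An element that clashes with something belongs to a star and hence has weight at most $\eta$, so the case $x=x'$ contributes at most $\eta$. Thus $\theta^2\leq q\eta$.
\end{proof}

For a positive integer $D$, let $\Omega=X^D$. Two points $u,v\in\Omega$ \emph{split at $i$} if $i$ is the smallest index for which $u_i$ and $v_i$ are on different sides. We define
$$\chi(u,v)=\left\{\begin{array}{ll}
\gamma(u_i,v_i) & \mbox{if $u,v$ split at $i$, and $u_j,v_j$ do not clash for any $j<i$,}\\
q & \mbox{in all other cases.}
\end{array}\right.$$
The function $\chi$ is symmetric, and $\chi(u,v)=q$ if $u$ and $v$ do not split at any index.

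\begin{lemma}\label{cut}
If $Y\subset\Omega$ has at least two points and $\chi(u,v)\neq q$ for all distinct $u,v\in Y$, then $Y$ has a monochromatic cut.
\end{lemma}

\begin{proof}
Any two points of $Y$ split at some index. Let $i$ be the smallest index that occurs, and let $Y_s=\{u\in Y:u_i\in X_s\}$ for $s=0,1$. Both sets are nonempty. A pair $u\in Y_0$, $v\in Y_1$ splits at $i$, so $u_iv_i$ is an edge of $\Gamma$ whose color is $\chi(u,v)$.

Let $u,u'\in Y_0$ be distinct and let $v\in Y_1$. The points $u$ and $u'$ split at an index larger than $i$, and $\chi(u,u')\neq q$. Therefore $u_i$ and $u'_i$ do not clash. Both are neighbors of $v_i$ in $\Gamma$, so $\chi(u,v)=\chi(u',v)$. The same argument applies with $Y_0$ and $Y_1$ interchanged. Hence all pairs between $Y_0$ and $Y_1$ have the same color.
\end{proof}

\section{Every color is locally dense}\label{density}

In this section and the next, $n$ is sufficiently large in terms of $q$, and
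$$D=\lceil3\log n\rceil,\qquad m=\left\lceil e^{30\sqrt{\log n\log\log n}}\right\rceil.$$
These choices ensure that
\begin{equation}\label{parameters}
D\geq8\sqrt q,\qquad 2^D>4n,\qquad D^8\leq m^{1/80},\qquad 640\log(4n)\log D\leq(\log m)^2.
\end{equation}
We show that every color has density at least $m^{-5}=n^{-o(1)}$ in every set that contains a $1/n$ fraction of $\Omega$.

\begin{lemma}\label{local}
Let $U\subset\Omega$ with $|U|\geq|\Omega|/n$, and let $c\in[q]$. Then at least $m^{-5}|U|^2$ ordered pairs of distinct points of $U$ have color $c$.
\end{lemma}

\begin{proof}
The \emph{$j$-prefix} of a point $u$ is the sequence $(u_1,\ldots,u_{j-1})$. Consider quadruples $(W,i,P,F)$ with $W\subset U$, $1\leq i\leq D+1$, and $P,F\subset\{1,\ldots,i-1\}$. We call such a quadruple \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item For each $j<i$, the $j$th coordinates of the points of $W$ are all on the same side.
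\item For each $j\in P$, the points of $W$ with any given $j$-prefix have at most $m^{19/20}$ different $j$th coordinates.
\item For each $j\in F$, the $j$th coordinates of the points of $W$ all lie in one star.
\item $|W|\geq(1-1/D)^{i-1}D^{-8(|P|+|F|)}|U|$.
\end{enumerate}
Conditions 1--3 are inherited by subsets of $W$. The quadruple $(U,1,\emptyset,\emptyset)$ is admissible, so we can fix an admissible quadruple $(W,i,P,F)$ for which $i+|F|$ is as large as possible.

\medskip

\noindent\emph{Step 1: $W$ is large and $i\leq D$.} Let $f=|P|+|F|$. We count the points of $W$ by choosing their coordinates in order. There are at most $2m$ choices for the $j$th coordinate if $j\geq i$, at most $m$ if $j<i$, and at most $m^{19/20}$ if $j\in P\cup F$. Since $|P\cup F|\geq f/2$, we get
$$|W|\leq2^{-(i-1)}m^{-f/40}|\Omega|.$$
On the other hand, $(1-1/D)^{i-1}\geq1/4$, so condition 4 and (\ref{parameters}) give
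$$|W|\geq\frac{D^{-8f}}{4}|U|\geq\frac{m^{-f/80}}{4n}|\Omega|.$$
It follows that $2^{i-1}m^{f/80}\leq4n$. In particular, $2^{i-1}<2^D$, so $i\leq D$. Moreover, $f\leq80\log(4n)/\log m$, and the last inequality in (\ref{parameters}) yields $D^{8f}\leq m$. Hence
\begin{equation}\label{large}
|W|\geq\frac{|U|}{4m}.
\end{equation}

\noindent\emph{Step 2: clashes before $i$ are rare.} Let $u,v$ be independent, uniformly random points of $W$, and let $j<i$. If $j\in F$, then $u_j$ and $v_j$ do not clash, by Lemma \ref{clash}. Suppose that $j\notin F$. If some star contained the $j$th coordinates of at least $D^{-8}|W|$ points of $W$, then these points would form a set $W'$ for which $(W',i,P,F\cup\{j\})$ is admissible, contradicting maximality. So Lemma \ref{clash} applies to the distribution of $u_j$ with $\eta=D^{-8}$. Summing over $j$, we obtain
\begin{equation}\label{rare}
\Pr[\mbox{$u_j$ and $v_j$ clash for some $j<i$}]\leq D\sqrt{qD^{-8}}\leq\frac1{8D^2}.
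\end{equation}

\noindent\emph{Step 3: $W$ branches at $i$.} For $s=0,1$, let $W_s=\{w\in W:w_i\in X_s\}$. If $|W_s|<|W|/D$, then $(W_{1-s},i+1,P,F)$ is admissible, again contradicting maximality. Therefore $|W_0|,|W_1|\geq|W|/D$.

\medskip

\noindent\emph{Step 4: both branches have many labels.} For each $i$-prefix $\pi$ that occurs in $W_s$, let $W_s(\pi)$ be the set of points of $W_s$ with this prefix. Let $B_s(\pi)$ be the set of $x\in X_s$ that are the $i$th coordinate of at least $|W_s(\pi)|/(2m)$ points of $W_s(\pi)$. As $|X_s|=m$, at least half of the points of $W_s(\pi)$ have their $i$th coordinate in $B_s(\pi)$. Call the points of $W_s(\pi)$ \emph{rich} if $|B_s(\pi)|\geq m^{19/20}$, and \emph{poor} otherwise.

We claim that, for each $s$, at least half of the points of $W_s$ are rich. Otherwise, let $W'$ consist of the poor points $w\in W_s$ with $w_i\in B_s(\pi)$, where $\pi$ is the $i$-prefix of $w$. Then
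$$|W'|\geq\frac{|W_s|}{4}\geq\frac{|W|}{4D}\geq D^{-8}|W|,$$
and $W'$ satisfies condition 2 for $j=i$. Hence $(W',i+1,P\cup\{i\},F)$ is admissible, a contradiction.

\medskip

\noindent\emph{Step 5: counting the pairs of color $c$.} Let $\mathcal E$ be the event that $u$ is a rich point of $W_0$, that $v$ is a rich point of $W_1$, and that $u_j$ and $v_j$ do not clash for any $j<i$. By Steps 3 and 4 and (\ref{rare}),
$$\Pr[\mathcal E]\geq\frac1{4D^2}-\frac1{8D^2}=\frac1{8D^2}.$$
The event $\mathcal E$ is determined by the $i$-prefixes $\pi,\pi'$ of $u,v$ and the sides of $u_i,v_i$. Condition on any values of these data for which $\mathcal E$ holds. Then $u$ and $v$ are independent and uniformly distributed on $W_0(\pi)$ and $W_1(\pi')$, respectively. By Lemma \ref{gadget}(c), there are $x\in B_0(\pi)$ and $x'\in B_1(\pi')$ with $\gamma(x,x')=c$. With conditional probability at least $1/(2m)^2$, we have $u_i=x$ and $v_i=x'$. In that case $u$ and $v$ split at $i$, and $\chi(u,v)=c$.

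Using (\ref{large}), we conclude that the number of ordered pairs of distinct points of $U$ with color $c$ is at least
$$\frac{|W|^2}{32D^2m^2}\geq\frac{|U|^2}{512D^2m^4}\geq\frac{|U|^2}{m^5}.$$
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sampling}

We now take a random sample of $n$ points of $\Omega$. To control its subsets that miss a color, we use the method of Kleitman and Winston \cite{KW}, much as Alon and R\"odl \cite{AR} did in their Ramsey constructions. Set $\ell=\lceil m^5\log n\rceil+1$, and note that $\ell\leq|\Omega|/n$.

\begin{lemma}\label{container}
Let $c\in[q]$. To every $T\subset\Omega$ one can assign a set $U(T)\subset\Omega$ with $|U(T)|<|\Omega|/n$ so that the following holds. Every $I\subset\Omega$ in which no two distinct points have color $c$ has a subset $T$ with $|T|\leq\ell$ and $I\subset T\cup U(T)$.
\end{lemma}

\begin{proof}
Let $G$ be the graph on $\Omega$ formed by the pairs of distinct points of color $c$, and fix an ordering of $\Omega$. Given an arbitrary set $I\subset\Omega$, start with $U=\Omega$ and $T=\emptyset$, and repeat the following step while $|U|\geq|\Omega|/n$. Let $w$ be the first vertex of maximum degree in $G[U]$, and delete $w$ from $U$. If $w\in I$, then also add $w$ to $T$ and delete all of its neighbors from $U$.

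Denote the final sets by $T(I)$ and $U(I)$. Running the procedure with $T(I)$ in place of $I$ produces the same steps, so $U(I)=U(T(I))$. By Lemma \ref{local}, each addition to $T$ multiplies $|U|$ by at most $1-m^{-5}$. Just before the last addition we have $|U|\geq|\Omega|/n$, so $|T(I)|\leq m^5\log n+1\leq\ell$. Finally, if $I$ is independent in $G$, then a point of $I$ leaves $U$ only by entering $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $p_1,\ldots,p_n\in\Omega$ independently and uniformly at random, and give the edge $ab$ of $K_n$ the color $\chi(p_a,p_b)$. If a vertex set spans no edge of color $q$, then its points are distinct. So property (i) holds for every outcome, by Lemma \ref{cut}.

Let $t=m^6$ and $k=\lceil t/2\rceil$. Since $\ell=o(t)$, we have $t-\ell\geq k$. Fix a color $c$, and suppose that some $t$-element set $A\subset[n]$ spans no edge of color $c$. Apply Lemma \ref{container} to $I=\{p_a:a\in A\}$. We obtain a set $J\subset[n]$ with $|J|\leq\ell$ such that, for $T=\{p_a:a\in J\}$, at least $k$ indices $b\notin J$ satisfy $p_b\in T\cup U(T)$.

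Now fix $J$ and condition on the points $p_a$ with $a\in J$. Each of the other points lies in $T\cup U(T)$ with probability at most $2/n$, independently. There are at most $(n+1)^\ell$ choices of $J$. Hence the probability that a set $A$ as above exists is at most
$$(n+1)^\ell\binom nk\left(\frac2n\right)^k\leq(n+1)^\ell\left(\frac{2e}{k}\right)^k\leq e^{\ell\log(n+1)-k}.$$
This tends to $0$, because $\ell\log(n+1)=O(m^5\log^2n)=o(m^6)$. By the union bound over the $q$ colors, there is an outcome in which every $t$ vertices span all colors. As $t\leq e^{200\sqrt{\log n\log\log n}}$, property (ii) follows.
\end{proof}

\section{A random construction of $K_4$-free graphs}\label{kfour}

In the graph below, every vertex has a label and a set of labels, and it sends edges to vertices whose labels belong to its set. The sets are large enough that a few of them always cover nearly all labels, and small enough that most pairs of them are disjoint. The notation of this section is independent of the previous ones.

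\begin{proof}[Proof of Theorem \ref{dominate}]
Set
$$s=\frac{12\log n}{\delta},\qquad m=\left\lceil\frac{8s^2}{\delta}\right\rceil,\qquad t=\left\lceil\frac m{\log n}\right\rceil.$$
Then $t\leq1200\,\delta^{-3}\log n$. Since $\delta\geq n^{-1/8}$ and $n$ is large, we also have $n/m\geq sn/m^2\geq n^{1/5}$.

Let $V$ be a set of $n$ vertices. For each $v\in V$, choose a uniformly random label $z(v)\in[m]$, and a random set $S(v)\subset[m]$ that contains each element with probability $s/m$. All choices are independent. With probability $1-o(1)$, the following statements hold.
\begin{enumerate}
\item[(a)] $|S(v)|\leq2s$ for every $v\in V$.
\item[(b)] For every $x\in[m]$, at most $2n/m$ vertices $v$ have $z(v)=x$.
\item[(c)] For all $x,y\in[m]$, at most $2sn/m^2$ vertices $v$ have $z(v)=x$ and $y\in S(v)$.
\item[(d)] For every $t$-element set $A\subset V$, the sets $S(u)$ with $u\in A$ cover all but at most $\delta m/4$ elements of $[m]$.
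\end{enumerate}
The first three follow from the Chernoff bound and the union bound. For (d), fix $A$ and a set $Z\subset[m]$ with $|Z|>\delta m/4$. The probability that $S(u)\cap Z=\emptyset$ for all $u\in A$ is
$$(1-s/m)^{t|Z|}\leq e^{-ts\delta/4}=n^{-3t},$$
and there are at most $n^t2^m\leq n^{2t}$ choices of $(A,Z)$.

Fix an outcome satisfying (a)--(d). Write $u\to v$ if
$$z(v)\in S(u)\qquad\mbox{and}\qquad S(u)\cap S(v)=\emptyset.$$
These conditions force $u\neq v$. Let $G$ be the graph on $V$ in which $u$ and $v$ are adjacent if $u\to v$ or $v\to u$.

Suppose that $G$ contains a $K_4$. Its four vertices carry at least six arcs, so it has distinct vertices $u,u',w$ with $u\to w$ and $u'\to w$. Then $z(w)\in S(u)\cap S(u')$, so $u$ and $u'$ are not adjacent, a contradiction. Thus $G$ is $K_4$-free.

By (a) and (b), each vertex sends at most $4sn/m$ arcs, and by (c) it receives at most $2sn/m$ arcs. So the maximum degree of $G$ is at most $6sn/m\leq\delta n$.

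Finally, let $A$ be a set of $t$ vertices. For each $x\in[m]$ that is covered by the sets $S(u)$ with $u\in A$, fix $u_x\in A$ with $x\in S(u_x)$. If a vertex $v$ has no neighbor in $A$, then either $z(v)$ is not covered, or $S(v)$ meets $S(u_{z(v)})$. By (b) and (d), at most $\delta n/2$ vertices are of the first kind. By (a) and (c), the number of vertices of the second kind is at most
$$m\cdot2s\cdot\frac{2sn}{m^2}=\frac{4s^2n}{m}\leq\frac{\delta n}2.$$
Hence all but at most $\delta n$ vertices have a neighbor in $A$, and the same holds for every superset of $A$.
\end{proof}

\section{Concluding remarks}\label{remarks}

\noindent \textbf{Pure pairs and VC-dimension.} Suppose that the neighborhoods $N(v)$ in an $n$-vertex graph form a set system of VC-dimension at most $d$. By Haussler's packing lemma \cite{H95}, any collection of neighborhoods with pairwise symmetric differences of size at least $n/(4t)$ has at most $Ct^d$ members, where $C=C(d)$. Take a maximal such collection, with $t=\lfloor(n/C)^{1/(d+1)}\rfloor$. By the pigeonhole principle, there are a vertex $w$ and a $t$-element set $A$ such that $|N(a)\triangle N(w)|<n/(4t)$ for all $a\in A$. For large $n$, at least $n/2$ vertices lie outside $A$ and outside all of these symmetric differences. Each of them is adjacent to all of $A$ or to none of $A$. This gives a pure pair with sides of size $\Omega(n^{1/(d+1)})$ and $n/4$, in contrast with Corollary \ref{pure}. We do not know whether the conjecture of Conlon, Fox, and Sudakov holds for triangle-free graphs. The graph in Section \ref{kfour} avoids transitively oriented triangles, but nothing prevents cyclic ones.

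\medskip

\noindent \textbf{Hedgehogs.} The \emph{hedgehog} of order $t$ is the $3$-uniform hypergraph with a body of $t$ vertices in which each pair of body vertices forms an edge with its own new vertex. Conlon, Fox, and R\"odl \cite{CFR} proved that its three-color Ramsey number is at most $t^{O(\log t)}$. Their method for lower bounds, combined with Theorem \ref{main}, shows that this is nearly tight. Take the coloring with $q=4$. No triangle contains all of the colors $1,2,3$, so we can give each triple a color from $\{1,2,3\}$ that appears on none of its pairs. The body of a monochromatic hedgehog then misses a color, so it has fewer than $e^{200\sqrt{\log n\log\log n}}$ vertices. Hence the Ramsey number is at least $t^{\Omega(\log t/\log\log t)}$.

\medskip

\noindent \textbf{The remaining gap.} The upper bound in Corollary \ref{order} has the same form as the lower bound of Buci\'c, Nguyen, Scott, and Seymour \cite{BNSS} for graphs. We have not been able to extend their bound to three or more colors. Such an extension would determine $\log h_q(n,H)$ up to a constant factor for all patterns covered by the corollary. Theorem \ref{main} also restricts what can be done for graphs: no argument that works equally well for three colors can improve the bound of \cite{BNSS} by more than a constant factor in the exponent.

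\end{document}
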